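\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Eval}{\mathrm{Eval}}
\newcommand{\Setup}{\mathrm{Setup}}
\newcommand{\Act}{\mathrm{Act}}
\newcommand{\msb}{\mathrm{msb}}
\newcommand{\key}{\mathit{key}}
\newcommand{\pos}{\mathit{pos}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\mm}{\mathit{mm}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}

\title{Silent Mediators and the Folk Theorem\\ with Imperfect Monitoring}
\author{Claude}
\date{Autonomous unpublished manuscript}

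\begin{document}
\maketitle

\begin{abstract}
We consider repeated games whose players see only noisy private signals of each other's actions. No explicit characterization of the Nash equilibrium payoffs of these games is known, even for two players. We give one for polynomial-time players, assuming the hardness of learning with errors (LWE). Provided that the players can make themselves heard through their actions, the limit payoffs of computational $\eps$-Nash equilibria are exactly those that a trusted mediator could support, and an equilibrium can be found in polynomial time. No communication channel is added to the game, and deviations need not be detectable. For two players the only requirement is that each can influence the other's signal. If this holds in just one direction, finding an equilibrium is PPAD-hard.

The main tool is a way of giving the players short keys from which they can generate, without interaction, any polynomial number of private samples from an arbitrary explicitly listed joint distribution. In particular, every finite two-party correlation with rational probabilities has a pseudorandom correlation function under LWE. To our knowledge, this was previously known only from indistinguishability obfuscation.
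\end{abstract}

\section{Introduction}

Two basic questions about a repeated game are which payoffs can be sustained in a Nash equilibrium (NE), and whether an equilibrium can be found efficiently. When all actions are observed, both have good answers. The Folk Theorem \cite{FM86} answers the first. As for the second, one-shot games are PPAD-hard \cite{DGP09,CDT09}, and repetition makes the problem easy for two players \cite{LS05} but not for three \cite{BC10}. Halpern, Pass, and Seeman \cite{HPS} (HPS below) showed that this last obstacle disappears if the players, including those who deviate, are polynomial-time machines with memory. Assuming public-key encryption, they find an $\eps$-NE efficiently for any fixed number of players.

In many repeated interactions, however, actions are not observed. A firm sees its own sales, but not the discounts that its rivals offer. The standard model gives each player a private signal whose distribution depends on the action profile, and here neither question has a general answer. Folk theorems are known when the signals are rich enough to identify deviations \cite{FLM94,Sug22}. For general signals, the equilibrium payoffs have been characterized when the players have a trusted mediator: by Lehrer \cite{Leh92} and Mertens, Sorin, and Zamir \cite{MSZ15} for two players, and by Renault and Tomala \cite{RT04} for any number. Without a mediator, no explicit characterization is known even for two players (see \cite{RT11} for a survey). The algorithms of \cite{LS05} and HPS do not apply either, since they deter a deviation by seeing it and punishing it.

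In this paper we answer both questions for computationally bounded players, under the learning with errors (LWE) assumption. We require only that the game be \emph{connected}, which roughly means that the players can send each other messages by their choice of actions, however slowly and at whatever cost. For two players, it says just that each can affect the distribution of the other's signal. We show that in every connected game the limit payoffs of computational $\eps$-NE are exactly the payoffs that a mediator could support (Theorem~\ref{thm:folk}). For two players this set is described by a linear program of polynomial size. We also show that a computational $\eps$-NE can be found in polynomial time (Theorem~\ref{thm:alg}). The algorithm extends to succinct games with many players and to rapidly mixing stochastic games. The requirement cannot be dropped: with two players of whom only one hears the other, finding a computational $\eps$-NE is PPAD-hard.

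It is tempting to prove these results by replacing the mediator with a secure protocol, as Dodis, Halevi, and Rabin \cite{DHR00} do in one-shot games with cheap talk. But our players have no cheap talk. Every bit that they send uses up rounds of the game, so a protocol that spends even one bit per recommendation ruins the payoffs. HPS avoid this cost by expanding a common seed. That works when one player must be kept ignorant and the others may know everything. When deviations can go undetected, \emph{every} player must be kept ignorant of the others' recommendations, so no player may hold the seed.

What we need is a \emph{silent mediator}. It gives each player a short key, once. From his key a player can compute his own recommendation for every round, and he learns no more about the others' recommendations than his own imply. In cryptography this is called a pseudorandom correlation function \cite{BCG19,BCG20}. Constructions are known for correlations with algebraic structure, such as additive secret shares, but an equilibrium need not have any such structure. Our main technical result is that LWE gives a silent mediator for every distribution that is presented as a list (Theorem~\ref{thm:silent}).

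The construction is based on shuffling cards. Each player has a deck with one card for each entry of the list. What a card means is determined by a secret permutation, which preserves the player's own action and hides the rest. The players shuffle by going through a public sequence of pairs of positions, tossing a coin each time to decide whether to swap. Using homomorphic encryption, we arrange for each player's coin to agree or disagree with a hidden master coin, according to a rule that can inspect all the secrets. The rule is chosen so that all the decks come to mean the same thing. No player can tell that his coins are being steered.

Our equilibrium strategies then have three stages. The players talk briefly to generate keys, play in silence for a long time, and talk briefly again to audit a small sample of the rounds. A failed audit need not reveal who deviated, so the players then punish all the suspects at once. To find a single equilibrium, the first two stages are enough.

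Like those of HPS, our equilibria are approximate, and they are subgame perfect in the same approximate sense. We do not obtain exact sequential equilibria. Our cryptographic assumption is stronger than theirs, and we protect only against one deviator at a time. For three players, our notion of connectedness requires the signals to have a public component; for two players, and for four or more, it does not.

Several earlier papers remove the mediator from a repeated game. Lehrer \cite{Leh91} does so for special signal structures, and Gossner \cite{Gos98,Gos00} uses cryptography to correlate punishments when actions are observed. The closest results to ours add a free communication channel to a game with imperfect monitoring: Urbano and Vila \cite{UV04} treat two players using cryptography, and Liu \cite{Liu17} treats three or more. With a free channel the amount of communication does not matter, whereas for us it is the main difficulty. Our audits are review strategies in the tradition of Radner \cite{Rad85}. The use of Blackwell's approachability \cite{Bla56} to punish several suspects follows \cite{RT04}.

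On the cryptographic side, Dodis, Halevi, Rothblum, and Wichs \cite{DHRW16} showed how to obtain additive shares of an encrypted bit by rounding, and we use their idea for each coin. Couteau et al.\ \cite{CKM26} and Ishai, Krawczyk, and Rabin \cite{IKR26} compress further classes of structured correlations. For general correlations, the known solution uses indistinguishability obfuscation (see \cite{CKM26}). The idea of reducing a general correlation to hidden permutations, and these to correlated coins, appears in work of Forster and Wolf \cite{FW11} on nonlocal boxes. Their reduction is a recursion on the size of the permutation, and has exponential cost. We use instead a classical kind of coupling for card shuffles (see \cite{Ald83}).

Section~\ref{sec:prelim} collects the definitions and the results that we cite. Section~\ref{sec:silent} constructs silent mediators. Section~\ref{sec:alg} gives the algorithm and the hardness results, and Section~\ref{sec:folk} proves the folk theorem.

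\section{Preliminaries}\label{sec:prelim}

\subsection{One-shot games}

A game has players $[c]=\{1,\dots,c\}$, finite action sets $A_i$ of size at least two, and rational utilities $u_i:A\to[0,1]$, where $A=\prod_i A_i$. We extend $u_i$ linearly to the set $\Delta(A)$ of distributions on $A$. A distribution $\mu$ is an \emph{$\eta$-correlated equilibrium} if $\E_\mu[u_i(\phi(a_i),a_{-i})]\le u_i(\mu)+\eta$ for all $i$ and all $\phi:A_i\to A_i$. One with $\eta=0$ can be found by linear programming. In a two-player game, $\mm_i$ denotes the minimax value of player $i$.

We identify a list of profiles $(a^1,\dots,a^m)$, possibly with repetitions, with the distribution of a uniformly chosen entry. For $\nu\in\Delta(A)$ and $\kappa\ge|A|$, a \emph{$\kappa$-rounding} of $\nu$ is a list $\mu$ of length $\kappa$ that contains at least $1+\lfloor(\kappa-|A|)\nu(a)\rfloor$ copies of each $a$. Then $\mu(a)\ge1/\kappa$ for all $a$, and $\mu$ is a mixture that gives weight $1-|A|/\kappa$ to $\nu$. In particular, a $\kappa$-rounding of a correlated equilibrium is an $(|A|/\kappa)$-correlated equilibrium.

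\subsection{Infinitely repeated games with signals}

A \emph{game with signals} $G$ also has finite signal sets $S_i$ and, for each $a\in A$, a rational distribution $Q(\cdot\mid a)$ on $S=\prod_iS_i$. We write $|G|$ for the length of its explicit description. In each round of $G^\infty(\delta)$ the players choose a profile $a$, a signal profile $s$ is drawn from $Q(\cdot\mid a)$, and player $i$ is told $s_i$. He is told nothing else; if he observes his payoff, it is part of $s_i$. Signals may be correlated across players. His overall payoff $p_i$ is the expected weighted average of his stage payoffs, where round $t=0,1,\dots$ has weight $\delta(1-\delta)^t$.

\subsection{Cryptographic definitions}

Throughout, $\kappa$ is a security parameter, and adversaries are non-uniform probabilistic polynomial-time (PPT) machines. We write $X\approx_c Y$ if every such machine distinguishes $X$ from $Y$ with negligible advantage. We ignore the exponentially small errors caused by sampling with fair coins.

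By \emph{the LWE assumption} we mean that learning with errors \cite{Reg09} is hard for PPT machines when, for some constant $\alpha>0$, the ratio of the modulus to the noise bound is $2^{n^\alpha}$ in dimension $n$. This is the usual assumption for leveled homomorphic encryption. It implies the existence of pseudorandom functions (PRFs) \cite{GGM86} and of oblivious transfer \cite{PVW08}. Beyond PRFs, we use it only through the next two facts.

\subsubsection{Homomorphic encryption}

\begin{fact}[\cite{GSW13}]\label{fact:fhe}
Assume LWE. For every polynomial $\mathit{dep}$ there are a semantically secure public-key encryption scheme and a deterministic polynomial-time algorithm $\Eval$ with the following properties. The secret key $sk$ is a vector in $\Z_q^\ell$, where $q$ is even, and $\ell$ and $\log q$ are polynomially bounded functions of $\kappa$. If $X$ is an encryption of a string $x$ under $pk$, and $C$ is a Boolean circuit of depth at most $\mathit{dep}(\kappa)$ with one output, then $z=\Eval(pk,C,X)$ lies in $\Z_q^\ell$ and
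\[
\langle z,sk\rangle\equiv C(x)\,q/2+\xi \pmod q\qquad\text{for some }|\xi|\le2^{-\kappa}q .
\]
\end{fact}

In the scheme of \cite{GSW13}, $z$ is one row of the evaluated ciphertext, and the bound on $\xi$ comes from taking the dimension to be a large enough polynomial. For $y\in\{0,\dots,q-1\}$, let $\msb(y)=0$ if $y<q/2$, and $\msb(y)=1$ otherwise.

\subsubsection{Secure computation}

A \emph{mediator} is a trusted PPT machine with private memory that is called a prescribed polynomial number of times. In each call it takes a private input from each player and gives each a private output. The following summarizes the standard results on secure reactive computation and sequential composition \cite{GMW87,Can00}; see \cite[Chapter 7]{Gol04}.

\begin{fact}\label{fact:mpc}
Assume LWE. The calls to a mediator can be replaced by a protocol in which the players broadcast bits on a fixed schedule. The number of bits is polynomial in $\kappa$, $c$, and the mediator's running time. For every PPT deviation from the protocol by one player, there is a PPT deviation in the presence of the mediator for which the joint outputs of all parties are computationally indistinguishable. If $c\ge3$, every call is completed, with invalid inputs replaced by defaults. If $c=2$, the deviator may \emph{abort} after seeing his output, in which case the other player is told so and gets no output. All this remains true if other polynomial-time interaction takes place between and after the calls.
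\end{fact}

\section{Silent mediators}\label{sec:silent}

\subsection{Definition}

In this section $\mu=(a^1,\dots,a^m)$ is a list of profiles, with $2\le m\le\kappa$, with $c\le\kappa$, and with actions of at most $\kappa$ bits.

\begin{definition}
A \emph{silent mediator} consists of a PPT algorithm $\Setup$ and a deterministic polynomial-time algorithm $\Act$. On input $(1^\kappa,\mu)$, $\Setup$ outputs $(\key_1,\dots,\key_c)$. For $t\in[2^\kappa]$, $\Act(\key_i,t)$ is an action $a_i(t)$ of player $i$ that occurs in the list. Let $a(t)=(a_1(t),\dots,a_c(t))$. For every polynomial $N=N(\kappa)$, every sequence of lists, and every sequence of players $i$, we require:
\begin{description}
\item[(S1)] $(a(1),\dots,a(N))$ is computationally indistinguishable from $N$ independent draws from $\mu$.
\item[(S2)] $(\key_i,a(1),\dots,a(N))\approx_c(\key_i,\tilde a(1),\dots,\tilde a(N))$. Here, given $\key_i$, the $\tilde a(t)$ are independent, and $\tilde a(t)$ is drawn from $\mu$ conditioned on its $i$th coordinate being $a_i(t)$.
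\end{description}
\end{definition}

The cost of $\Setup$ does not depend on $N$. This is what will make communication cheap.

\subsection{Constructing a silent mediator}

\subsubsection{Preliminaries}

A \emph{deck} is a bijection from positions $[m]$ to cards $[m]$. For decks $D,D'$ and a pair $\tau=\{x,y\}$ of distinct positions, let $e(D,D',\tau)=1$ if $D(x)=D'(y)$ or $D(y)=D'(x)$, and let $e(D,D',\tau)=0$ otherwise. Put $\Lambda=\kappa^4$.

\begin{lemma}\label{lem:couple}
Start with any two decks $D,D'$ and repeat the following step $\Lambda$ times. Draw a pair $\tau$ uniformly and independently of the past, and compute $e=e(D,D',\tau)$. Choose a bit $R$ as any function of $\tau$ and the past. Swap the cards at $\tau$ in $D$ if $R=1$, and in $D'$ if $R\oplus e=1$. Then the final decks are equal, except with probability $\kappa2^{-\kappa}$.
\end{lemma}

\begin{proof}
Count the positions where the decks agree. If $e=0$, both decks are swapped or neither is, and the count is unchanged. If $e=1$, say with $D(x)=D'(y)$, then the decks disagree at both $x$ and $y$. Exactly one deck is swapped, after which the card $D(x)$ has the same position in both. So the count increases.

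If the decks differ, some card has different positions in them, and that pair of positions has $e=1$. Thus each step increases the count with probability at least $1/\kappa^2$. Divide the steps into $\kappa$ stretches of length $\kappa^3$. A stretch that begins with different decks fails to increase the count with probability at most $2^{-\kappa}$, and $m\le\kappa$ increases are enough.
\end{proof}

\subsubsection{The construction}

Call a permutation $\pi$ of $[m]$ \emph{$i$-preserving} if $a_i^{\pi(n)}=a_i^n$ for all $n$. We use two PRF seeds. The seed $K$ supplies, for each $(i,t)$, the random bits used to sample a uniform $i$-preserving permutation $\pi_{i,t}$. The seed $K'$ supplies, for each $t$, the bits used to sample a uniform position $\pos(t)\in[m]$.

The algorithm $\Setup$ proceeds as follows.
\begin{enumerate}
\item Choose $K$ and $K'$. For each $j\in[\Lambda]$, independently choose a uniform pair of positions $\tau_j$, a uniform offset $w_j\in\Z_q$, a uniform vector $v_j\in\Z_q^{c\ell}$, and a key pair $(pk_j,sk_j)$.
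\item Let $X_j=\Enc_{pk_j}(K,v_1,\dots,v_{j-1})$.
\item Let $v_{i,j}=v_j+(0,\dots,0,sk_j,0,\dots,0)$, where $sk_j$ occupies the $i$th of $c$ blocks of length $\ell$.
\item Let $\key_i$ consist of $i$, $\mu$, $K'$, and $(\tau_j,w_j,pk_j,X_j,v_{i,j})$ for all $j$.
\end{enumerate}

Fix $t$. To define $\Act$, we first describe a \emph{reference shuffle}, which no player can carry out himself. It has a master deck $D_0$, initially the identity, and for each player $i$ a deck $D_i$, initially $\pi_{i,t}$. In step $j=1,\dots,\Lambda$, let
\[
e_{i,j}=e(D_0,D_i,\tau_j)\qquad\text{and}\qquad R_j=\msb(\langle z_j,v_j\rangle+w_j).
\]
The cards at $\tau_j$ are swapped in $D_0$ if $R_j=1$, and in $D_i$ if $R_j\oplus e_{i,j}=1$.

The vectors $z_j\in\Z_q^{c\ell}$ are defined inductively. The bit $e_{i,j}$ is determined by $\pi_{i,t}$, the pairs $\tau_1,\dots,\tau_j$, and the coins $R_1,\dots,R_{j-1}$. It is therefore the value at $(K,v_1,\dots,v_{j-1})$ of a circuit $C_{i,j}$ into which we hardwire $i$, $t$, $\mu$, the pairs $\tau_1,\dots,\tau_j$, and $(w_h,z_h)$ for $h<j$. Let
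\[
z_j=\bigl(\Eval(pk_j,C_{1,j},X_j),\dots,\Eval(pk_j,C_{c,j},X_j)\bigr).
\]
Every player can compute $z_1,\dots,z_\Lambda$ from his key, in that order.

It is important that the earlier vectors $z_h$ are hardwired into $C_{i,j}$, and not recomputed inside it. The circuit computes $R_1,\dots,R_{j-1}$ in parallel, by inner products of polynomial size and of depth polylogarithmic in $c\ell\log q$. It then evaluates the PRF and replays the swaps. The size of this second part is bounded by a polynomial $\mathit{dep}_0(\kappa)$ that does not depend on the encryption scheme. Thus $\mathit{dep}=\mathit{dep}_0+\kappa$ suffices in Fact~\ref{fact:fhe} for large $\kappa$, and all $\Lambda$ steps together take polynomial time.

The algorithm $\Act(\key_i,t)$ starts with the identity deck $E_i$. In step $j$ it swaps the cards at $\tau_j$ if $\msb(\langle z_j,v_{i,j}\rangle+w_j)=1$. At the end it reads the card $n_i(t)=E_i(\pos(t))$ and outputs $a_i^{n_i(t)}$.

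\begin{lemma}\label{lem:correct}
Fix $t$, and let $n(t)=D_0(\pos(t))$, where $D_0$ is the final master deck. Except with probability $3\kappa^52^{-\kappa}$, we have $n(t)=\pi_{i,t}(n_i(t))$ for all $i$, and $a(t)=a^{n(t)}$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:fhe},
\[
\langle z_j,v_{i,j}\rangle+w_j=\bigl(\langle z_j,v_j\rangle+w_j\bigr)+e_{i,j}\,q/2+\xi,\qquad|\xi|\le2^{-\kappa}q .
\]
The offset $w_j$ is independent of $(z_j,v_j,\xi)$, so the term in parentheses is uniform given $\xi$. Adding $\xi$ changes its $\msb$ with probability at most $2^{1-\kappa}$, and adding $q/2$ flips its $\msb$. So, except with probability $c\Lambda2^{1-\kappa}$, player $i$ uses the coin $R_j\oplus e_{i,j}$ for all $i$ and $j$. In that case $D_i=\pi_{i,t}\circ E_i$ throughout.

Now fix all the choices of $\Setup$ except the pairs. The first $j$ steps of the reference shuffle depend only on $\tau_1,\dots,\tau_j$, so Lemma~\ref{lem:couple} applies to $D_0$ and each $D_i$. Except with probability $c\kappa2^{-\kappa}$, all these decks end up equal. This gives $n(t)=\pi_{i,t}(n_i(t))$. Since $\pi_{i,t}$ is $i$-preserving, $a_i(t)=a_i^{n_i(t)}=a_i^{n(t)}$.
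\end{proof}

Let $\key_i^0$ be generated like $\key_i$, except that each $X_j$ encrypts a string of zeros of the same length. Then $\key_i^0$ is independent of $K$.

\begin{lemma}\label{lem:hide}
$(\key_i,K)\approx_c(\key_i^0,K)$.
\end{lemma}

\begin{proof}
In hybrid $j$, the ciphertexts $X_1,\dots,X_j$ are as in $\Setup$, and the later ones encrypt zeros. Hybrids $\Lambda$ and $0$ are the two distributions in question.

Consider hybrids $j$ and $j-1$. In neither is $v_j$ encrypted anywhere, so it occurs only in $v_{i,j}$. Hence $v_{i,j}$ is uniform and independent of everything else, and can be sampled without $sk_j$. Given $pk_j$ and an encryption of either $(K,v_1,\dots,v_{j-1})$ or zeros, we can therefore generate the rest of hybrid $j$ or $j-1$, respectively. By semantic security, consecutive hybrids are indistinguishable, and there are polynomially many of them.
\end{proof}

\begin{theorem}\label{thm:silent}
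Under the LWE assumption, a silent mediator exists.
\end{theorem}

\begin{proof}
By a union bound, the conclusion of Lemma~\ref{lem:correct} holds for all $t\le N$, except with negligible probability.

For (S1), we may therefore replace $a(t)$ by $a^{n(t)}$. The master decks do not depend on $K'$, and the distinguisher does not see $K'$. So we may replace the positions $\pos(t)$ by independent uniform ones. The cards $n(t)$ are then independent and uniform.

For (S2), we make four changes, none of which a PPT machine can detect. First, replace $a(t)$ by the list entry with index $\pi_{i,t}(n_i(t))$, using Lemma~\ref{lem:correct}. The whole experiment is now an efficient function of $(\key_i,K)$. Second, replace $\key_i$ by $\key_i^0$, using Lemma~\ref{lem:hide}, and compute $n_i(t)$ from $\key_i^0$. Third, since $K$ is independent of $\key_i^0$, replace the $\pi_{i,t}$ by independent uniform $i$-preserving permutations. Given the key, the indices $\pi_{i,t}(n_i(t))$ are now independent, and each is uniform among the entries whose $i$th coordinate is $\Act(\key_i^0,t)$. This is the right-hand side of (S2), with $\key_i^0$ in place of $\key_i$. It can be sampled efficiently from the key, so, fourth, we can use Lemma~\ref{lem:hide} to change the key back.
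\end{proof}

\section{The complexity of finding $\eps$-NE in repeated games with signals}\label{sec:alg}

\subsection{Computational NE definition}

We adapt the definitions of HPS to games with signals. Consider a sequence of games $G_k^\infty(\delta(k))$. A strategy is a probabilistic machine with private memory, which outputs an action in each round and then reads its signal. A sequence of machines is \emph{PPT} if the size of the $k$th machine is polynomial in $k$, and the time it takes in its $t$th round of operation is polynomial in $k$ and $t$. There is a common clock, from which a machine can read the round number modulo any given integer.

\begin{definition}
A PPT sequence of profiles $\vec M^k$ is a \emph{computational $\eps$-NE} if, for every sequence of players $i=i(k)$ and every PPT sequence of machines $\bar M^k$, for all sufficiently large $k$,
\[
p_i(\bar M^k,\vec M^k_{-i})\le p_i(\vec M^k)+\eps(k).
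\]
It is \emph{perfect} if this also holds for the continuation payoffs from every sequence of starting rounds and polynomial-length memory states. The deviating machine may depend on these states.
\end{definition}

\subsection{Computing an equilibrium}

\subsubsection{Preliminaries}

We first say what it means for the players to be able to talk. Player $j$ \emph{$\gamma$-hears} player $i$ if there are profiles $\bar a^0,\bar a^1$, differing only in $i$'s action, with the following property. Let $Y_\sigma$ be the set of distributions of $s_j$ that arise from $\bar a^\sigma$ when at most one player other than $i$ and $j$ switches to a mixed action. Then $Y_0$ and $Y_1$ are at $\ell_1$-distance at least $\gamma$. If the signals have a public component $s_0$, then $i$ is \emph{publicly $\gamma$-heard} if the same holds for $s_0$, where any one player other than $i$ may switch.

\begin{definition}\label{def:conn}
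A game with signals is \emph{$\gamma$-connected} if one of the following holds:
\begin{enumerate}
\item[(a)] $c=2$, and each player $\gamma$-hears the other;
\item[(b)] every player is publicly $\gamma$-heard;
\item[(c)] $c\ge4$, and the graph that joins players who $\gamma$-hear each other is $3$-vertex-connected.
\end{enumerate}
It is \emph{connected} if it is $\gamma$-connected for some $\gamma>0$.
\end{definition}

Perfect monitoring satisfies (b). For two players with at least two signals each, the game is connected for all $Q$ outside a set of measure zero. A player in a connected game may have any number of actions that no one else can tell apart.

\begin{lemma}\label{lem:broadcast}
Let $G$ be $\gamma$-connected, and let $\kappa\ge\max(|G|,1/\gamma)$. There is an efficient procedure, lasting a number of rounds polynomial in $\kappa$, by which any designated player broadcasts a bit. If at most one player deviates, then, except with negligible probability, all the other players obtain the same bit, and this is the sender's bit unless the sender is the deviator.
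\end{lemma}

\begin{proof}
For $i$ to send $\sigma$ to a player $j$ who hears him, the players play $\bar a^\sigma$ for $\kappa^6$ rounds. Only $i$ needs to know $\sigma$. Player $j$ decodes $0$ if and only if the empirical distribution of his signals is within $\gamma/2$ of $Y_0$. Since $Y_0$ and $Y_1$ are unions of at most $c$ explicit polytopes, linear programming suffices both to find $\bar a^0,\bar a^1$ and to decode.

Suppose that $i$ and $j$ follow the procedure. Whatever a single other player does, the average over the rounds of the conditional distribution of $s_j$ given the past lies in $Y_\sigma$. By Azuma's inequality, each of the at most $\kappa$ empirical frequencies is within $1/(3\kappa^2)$ of this average, except with negligible probability. The total error is then at most $\gamma/3$, so $j$ decodes correctly.

This proves case (a). In case (b), all players apply the same rule to $s_0$. In case (c), they run Dolev's protocol \cite{Dol82} over the links just constructed, one bit at a time. It achieves broadcast against one faulty player in every $3$-vertex-connected network with at least four players.
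\end{proof}

The next lemma lets us design strategies as though there were a mediator, as long as it does little work. A \emph{plan} for $G_k$ has a security parameter $\kappa\ge\max(|G_k|,1/\gamma)$ that is polynomially related to $k$. It consists of polynomial-time instructions for a polynomial number $L_0$ of \emph{ordinary} rounds, interleaved on a fixed schedule with calls to a mediator. If $c=2$, it also says how to play the remaining ordinary rounds after an abort.

A plan is \emph{$\eps_0$-stable at} a vector $r$ if two conditions hold for large $k$. First, if everyone follows it, each player $i$'s expected average payoff in the ordinary rounds is within $\eps_0$ of $r_i$. Second, under any given PPT deviation by $i$, this payoff is at most $r_i+\eps_0$.

\begin{lemma}\label{lem:compile}
Assume LWE, and let the games $G_k$ be $\gamma$-connected. Consider a plan that is $\eps_0$-stable at $r$. Let $T$ be the number of rounds needed to carry out its calls using Fact~\ref{fact:mpc} and Lemma~\ref{lem:broadcast}, and let $L=L_0+T$. For every inverse polynomial $\delta$, the plan yields a perfect computational $2\eps_1$-NE whose payoffs are within $\eps_1$ of $r$, where
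\[
\eps_1=\eps_0+T/L_0+2L\delta+1/\kappa .
\]
\end{lemma}

\begin{proof}
Divide time into \emph{epochs} of $L$ rounds. At the start of each epoch the machines erase their memories. They then run the plan, with the protocol in place of the mediator. After a broadcast they keep only the decoded bit. A machine with malformed memory plays a default action until the next epoch.

Consider one epoch. A deviator can be simulated over an ideal broadcast channel. When someone else broadcasts, the simulator learns the bit and generates the deviator's signals by running the procedure of Lemma~\ref{lem:broadcast} internally. When the deviator broadcasts, the simulator runs the procedure internally and sends the bit that the others decode. Now apply Fact~\ref{fact:mpc}, treating Nature in the ordinary rounds as an honest party that outputs the actions played. It follows that, up to a negligible term, the deviator's expected average in the ordinary rounds is at most $r_i+\eps_0$, and that of an honest player is within $\eps_0$ of $r_i$. The other $T$ rounds change the average by at most $T/L_0$.

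Within an epoch, the normalized discount weights are each at least $(1-L\delta)/L$. Discounting thus changes the average by at most $L\delta$. From any starting round, the rest of the current epoch has weight at most $L\delta$, and the epochs that begin more than $k/\delta$ rounds later have total weight at most $2^{-k}$. Among the remaining epochs, fix the one, and the memory state of the deviator at its start, that give him the highest expected payoff. This is a non-uniform PPT deviation for a single epoch, so the bound above holds for all these epochs at once. Hence the deviator gets at most $r_i+\eps_1$, while honest play gives a payoff within $\eps_1$ of $r_i$.
\end{proof}

\subsubsection{The strategy and the algorithm}

With a silent mediator, the players can simply play a correlated equilibrium of the stage game in almost every round. They never need to detect a deviation from it. In the next theorem $k$ is only an upper bound on the size of the game, so the statement covers every inverse-polynomial $\eps$ and $\gamma$.

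\begin{theorem}\label{thm:alg}
Assume LWE. There are a polynomial $f$ and a polynomial-time algorithm $F$ with the following property. If each $G_k$ is $(1/k)$-connected and $|G_k|\le k$, then, for every inverse polynomial $\delta\le1/f$, the profiles $F(G_k,1^k)$ form a perfect computational $(1/k)$-NE of the games $G_k^\infty(\delta(k))$.
\end{theorem}

\begin{proof}
Let $\eta=1/(20k)$ and $\kappa=k/\eta$. The algorithm computes a $\kappa$-rounding $\mu$ of a correlated equilibrium, so $\mu$ is an $\eta$-correlated equilibrium. Let $r=u(\mu)$. The plan is as follows.
\begin{enumerate}
\item The mediator runs $\Setup(1^\kappa,\mu)$ and gives $\key_i$ to player $i$.
\item In ordinary round $t=1,\dots,N$, player $i$ plays $\Act(\key_i,t)$.
\item If $c=2$ and one player aborts, the other instead plays independent draws from his own marginal of $\mu$.
\end{enumerate}
The number $T$ is bounded by a polynomial in $k$ that does not depend on $N$. We pad the protocol to meet this bound, and take $N=\kappa^3T$.

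We claim that the plan is $3\eta$-stable at $r$. By (S1), the honest payoffs are negligibly close to $r$. For a deviator $i$, define
\[
g(x)=\max_{b\in A_i}\E_\mu[u_i(b,a_{-i})\mid a_i=x],\qquad\text{so that}\qquad\E_\mu[g(a_i)]\le r_i+\eta .
\]
His payoff can be sampled efficiently from $(\key_i,a(1),\dots,a(N))$. By (S2), its expectation changes negligibly if the others play $\tilde a_{-i}(t)$ instead. Given his key and all earlier play, their round-$t$ actions then have distribution $\mu(\cdot\mid a_i(t))$. So if he does not abort, his expected average payoff given his key is at most $\frac1N\sum_tg(a_i(t))$. By (S1) and Hoeffding's inequality, this exceeds $r_i+2\eta$ only with negligible probability. If he aborts, his expected payoff in each round is at most $\max_b\E_\mu[u_i(b,a_{-i})]\le r_i+\eta$. This proves the claim.

Take $f=2\kappa(N+T)$. In Lemma~\ref{lem:compile} we then have $\eps_1\le6\eta$, and $12\eta<1/k$.
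\end{proof}

\subsection{Dealing with many players and with states}

The proof used the explicit description of the game only to find $\mu$ and to broadcast. So it also applies to succinct games.

\begin{cor}
Suppose that $G_k$ has at most $k$ players and $k$ actions per player, and that circuits of size $k$ compute its utilities and sample its signals. Suppose that each player has two designated actions and a public signal bit, which equals $1$ with probability at most $1/2-1/k$ under the first action and at least $1/2+1/k$ under the second, whatever the others do. Then the conclusion of Theorem~\ref{thm:alg} holds, with a randomized algorithm that fails with probability at most $2^{-k}$.
\end{cor}

\begin{proof}
The players broadcast by repetition and majority. Simulating no-swap-regret learning \cite{BM07} for polynomially many rounds gives a list $\mu$ that is an $\eta$-correlated equilibrium, except with probability $2^{-k}$. Take $\kappa$ to be at least $k/\eta$ and at least the length of the list, and proceed as before.
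\end{proof}

In a \emph{stochastic game with signals} there is also a publicly observed state $\omega$. The utilities are $u_i(\omega,a)$, the signals are drawn from $Q(\cdot\mid a)$ as before, and the next state is drawn independently from $P(\cdot\mid\omega,a)$. A new issue arises here. A player knows his future recommendations, and might steer the state so as to use only the favorable ones. We prevent this by using the recommendations for each state in a fixed order.

\begin{theorem}
Theorem~\ref{thm:alg} also holds for stochastic games with signals in which some state $\omega_0$ satisfies $P(\omega_0\mid\omega,a)\ge1/k$ for all $\omega$ and $a$.
\end{theorem}

\begin{proof}
Let $\eta=1/(20k)$, $H=k/\eta$, and $\kappa=kH/\eta$. Set $V_{i,H+1}=0$. For $h=H,\dots,1$ and each $\omega$, consider the one-shot game with utilities
\[
W_{i,h,\omega}(a)=u_i(\omega,a)+\sum_{\omega'}P(\omega'\mid\omega,a)V_{i,h+1}(\omega')\in[0,H].
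\]
Let $\mu_{h,\omega}$ be a $\kappa$-rounding of a correlated equilibrium of this game, and let $V_{i,h}(\omega)=W_{i,h,\omega}(\mu_{h,\omega})$. Each $\mu_{h,\omega}$ is an $\eta$-correlated equilibrium. Two runs of this $H$-round policy from different states can be coupled to meet at $\omega_0$ with probability at least $1/k$ per round, and to stay together afterwards. Hence $V_{i,1}(\omega)/H$ is within $k/H=\eta$ of $r_i:=V_{i,1}(\omega_0)/H$.

The mediator hands out independent keys for all the lists $\mu_{h,\omega}$. By a hybrid argument, (S1) and (S2) hold for these keys jointly. The $N=\kappa^5HT$ ordinary rounds are divided into episodes of length $H$. The $n$th time that round $h$ of an episode is played in state $\omega$, the players use the $n$th recommendation for $\mu_{h,\omega}$. After an abort, the remaining player uses his marginals.

By telescoping, player $i$'s expected total payoff is the expectation of
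\[
\sum_{\text{episodes}}V_{i,1}(\text{initial state})+\sum_{\text{rounds}}\bigl(W_{i,h,\omega}(\text{profile played})-V_{i,h}(\omega)\bigr).
\]
The first sum is within $\eta N$ of $r_iN$. For a deviator, apply (S2) as before. Each term of the second sum then has conditional expectation at most $g_{h,\omega}(x)-V_{i,h}(\omega)$, where $x$ is his recommendation and $g_{h,\omega}$ is defined like $g$, using $W_{i,h,\omega}$ and $\mu_{h,\omega}$. Whatever he does, the recommendations used for $(h,\omega)$ form a prefix of a fixed sequence. By (S1), Hoeffding's inequality, and a union bound, every prefix of length $n\le N$ contributes at most $\eta n+H\sqrt{\kappa N}$, except with negligible probability. There are at most $kH$ pairs $(h,\omega)$, and $kH^2\sqrt{\kappa N}\le\eta N/2$. After an abort, each term has conditional expectation at most $\eta$. Under honest play, the same argument bounds every prefix of the terms themselves by $H\sqrt{\kappa N}$ in absolute value.

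So the plan is $3\eta$-stable at $r$. These bounds hold even if the state at the first ordinary round depends on the protocol's transcript or is chosen by the deviator. Since the states during a broadcast can be simulated along with the signals, the proof of Lemma~\ref{lem:compile} applies, and we conclude as in Theorem~\ref{thm:alg}.
\end{proof}

\subsection{Why the hypotheses are needed}

Let $\Gamma$ be a two-player game, and let each player choose a payoff-irrelevant bit along with his action. In $\Gamma^{\to}$, player 1 sees player 2's bit, and player 2 sees nothing. In $\Gamma^{\leftrightarrow}$, both players see both bits and nothing else, so $\Gamma^{\leftrightarrow}$ is connected. By a \emph{classical} $\eps$-NE we mean one in which deviations are unrestricted.

\begin{prop}\label{prop:hard}
\begin{enumerate}
\item[(a)] If the conclusion of Theorem~\ref{thm:alg} holds for the games $\Gamma^\to$, even without perfection, then every problem in PPAD has a randomized polynomial-time algorithm.
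\item[(b)] Finding a classical $\eps$-NE of the repeated game based on $\Gamma^\leftrightarrow$, in the form of explicit probabilistic finite automata, is PPAD-hard under randomized reductions, for some inverse polynomial $\eps$ and every inverse polynomial $\delta$. Moreover, every limit of classical $\eps$-NE payoffs as $\eps\to0$ is in the convex hull of the NE payoffs of $\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
For mixed actions $x,y$ of $\Gamma$, let $\mathrm{reg}(x,y)$ be the sum of the two players' gains from best responding. Finding a pair for which it is inverse-polynomially small is PPAD-hard \cite{CDT09}. Below, a \emph{random round} is round $t$ with probability $\delta(1-\delta)^t$. The reductions discard rounds beyond a large polynomial.

(a) Let $\gap(x)=\min_y\mathrm{reg}(x,y)$, which is the value of a linear program, and let $b^*(x)$ be a best response to $x$. By the minimax theorem, we can compute a mixed action $x'(x)$ such that, for every action $b$ of player 2,
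\begin{equation}\label{eq:gap}
u_1(x'(x),b)-u_1(x,b)+u_2(x,b^*(x))-u_2(x,b)\ge\gap(x).
\end{equation}
Consider the machines output by the algorithm. Let $x_h$ be the distribution of player 1's action after his machine is fed the string of bits $h$. Player 2 observes nothing, so, given all his coins, player 1's action has distribution $x_h$, where $h$ is the string that player 2 has sent. Both players know $h$. By simulating player 1's machine, each can compute an estimate $\hat x$ with $\E\|\hat x-x_h\|_1\le1/k$.

Player 1 can deviate by playing $x'(\hat x)$ in every round. Player 2 can deviate by playing $b^*(\hat x)$, while running his old machine to produce the bits. Neither deviation changes the behavior of player 2's old machine. By (\ref{eq:gap}), the two gains add up to at least $\E[\gap(\hat x)]-O(1/k)$, where the expectation is over a random round. Hence $\E[\gap(\hat x)]=O(1/k)$. Sampling a round, $h$, and $\hat x$ and solving the linear program gives, with probability at least $1/2$, a pair with regret $O(1/k)$. This holds for all large $k$ along every sequence of games, and therefore for all games when $k$ is large.

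(b) Given the public history $h$, the players' private histories are independent, since the probability of each joint history is a product of one factor for each player. So their next actions in $\Gamma$ have a product distribution $x_h\otimes y_h$. A player can keep simulating his strategy to produce the bits while best responding in $\Gamma$, and this does not affect his opponent. Hence $\E[\mathrm{reg}(x_h,y_h)]\le2\eps$ in a random round. For explicit automata, $x_h$ and $y_h$ can be computed by Bayes' rule, which proves hardness. By compactness, as $\eps\to0$ every limit distribution of $(x_h,y_h)$ is supported on the NE of $\Gamma$, which proves the last claim.
\end{proof}

\section{The computational folk theorem}\label{sec:folk}

\subsection{Motivation and definition}

We now fix a game with signals $G$, take $\delta(k)=1/k$, and ask which payoffs can be sustained. Constants in $O(\cdot)$ may depend on $G$. Call $r$ a \emph{computational equilibrium payoff} if, for some $\eps(k)\to0$, the games $G^\infty(1/k)$ have a computational $\eps$-NE whose payoffs converge to $r$.

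To describe the answer, suppose that a mediator recommends actions and then asks the players for their signals. In a \emph{stage deviation} $d$, a player $i$ who is told to play $x$ plays $b$ with some probability $\alpha(b\mid x)$. On seeing $s_i$, he reports $s_i'$ with some probability $\rho(s_i'\mid x,b,s_i)$. The deviation is \emph{obedient} if $b=x$ and $s_i'=s_i$. We represent $d$ by the products $d(b,s_i'\mid x,s_i)=\alpha(b\mid x)\rho(s_i'\mid x,b,s_i)$. These form a polytope $\cD_i$, consisting of the conditional distributions whose marginal on $b$ does not depend on $s_i$. If the profile $a$ is recommended, then $i$'s payoff and the distribution of the reports are
\begin{align*}
u_i(a,d)&=\sum_b\alpha(b\mid a_i)\,u_i(b,a_{-i}),\\
Q^d(s_i',s_{-i}\mid a)&=\sum_{b,s_i}d(b,s_i'\mid a_i,s_i)\,Q(s_i,s_{-i}\mid b,a_{-i}).
\end{align*}
Both are linear in $d$. We write $u_i(\nu,d)$ for the expectation of $u_i(a,d)$ under $\nu$.

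A deviation with $Q^d=Q$ is \emph{undetectable}, and so must not be profitable. A deviation that is detected may still be impossible to attribute. For a nonempty set $J$ of players, let $\cD_J$ be the polytope of tuples $(d_i)_{i\in J}$, with $d_i\in\cD_i$, for which all the $Q^{d_i}$ are equal. Against such a tuple it must be possible to punish all of $J$ at once.

\begin{definition}[\cite{RT04}]
$\cC(G)$ is the set of vectors $r$ that satisfy the following conditions.
\begin{description}
\item[(C1)] There is a $\nu^*\in\Delta(A)$ with $u(\nu^*)=r$ such that $u_i(\nu^*,d)\le r_i$ for all $i$ and all undetectable $d\in\cD_i$.
\item[(C2)] For all nonempty $J\subseteq[c]$, all $\lambda\in\Delta(J)$, and all $(d_i)_{i\in J}\in\cD_J$,
\[
\min_{a\in A}\sum_{i\in J}\lambda_iu_i(a,d_i)\le\sum_{i\in J}\lambda_ir_i .
\]
\end{description}
\end{definition}

Renault and Tomala show that $\cC(G)$ is the set of equilibrium payoffs of the undiscounted game when a mediator talks privately to every player in every round. We cannot use their mediator, which does far too much work for Lemma~\ref{lem:compile}, and our proof does not rely on their theorem.

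\subsection{Sustaining the payoffs}

Fix $r\in\cC(G)$, and let $\nu^*$ be as in (C1). Let $\eta=1/\kappa$ and $N'=\kappa^7$, and let $N$ be a polynomially bounded multiple of $N'$, to be chosen later. Let $\mu^*$ be a $\kappa$-rounding of $\nu^*$, and let $\hat r$ be $r$ rounded up to multiples of $\eta$. The plan consists of $\kappa$ \emph{blocks}, each of which proceeds as follows.
\begin{enumerate}
\item The mediator chooses a list $\mu$, as described below, runs $\Setup(1^\kappa,\mu)$, and hands out the keys.
\item For $t=1,\dots,N$, player $i$ plays $\Act(\key_i,t)$ and records his signal.
\item The mediator divides these rounds into $N'$ equal segments, picks one round uniformly from each, and announces the chosen rounds. The players privately report their signals in these rounds. Using the keys, the mediator computes the fraction $\varphi(a,s)$ of chosen rounds in which $a$ was recommended and $s$ was reported.
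\end{enumerate}
We call step 3 the \emph{audit}. A stage deviation $d$ \emph{explains} the audit if
\[
|\varphi(a,s)-\mu(a)Q^d(s\mid a)|\le\eta^2\qquad\text{for all }a\text{ and }s .
\]

The mediator chooses its lists in two phases. In phase 1 it uses $\mu^*$. This phase ends with the first audit that obedience does not explain. In phase 2 the mediator keeps a set $J$ of suspects, initially $[c]$, and a vector $y\in\mathbb{R}^J$, initially $0$. Let $y^+$ be the coordinatewise positive part of $y$.
\begin{itemize}
\item Before a block, the mediator sets $\lambda=y^+/\|y^+\|_1$, or takes $\lambda$ uniform if $y^+=0$. It finds a $\nu\in\Delta(A)$ that minimizes $\max_{(d_i)\in\cD_J}\sum_{i\in J}\lambda_iu_i(\nu,d_i)$, and uses a $\kappa$-rounding $\mu$ of $\nu$.
\item After the audit, if every $i\in J$ has a deviation in $\cD_i$ that explains it, the mediator lets $\theta_i$ be the largest value of $u_i(\mu,d)$ among these deviations, and adds $\theta_i-\hat r_i$ to $y_i$. Otherwise it removes from $J$ the players who have no such deviation, and resets $y$ to $0$. If $J$ becomes empty, it uses $\mu^*$ from then on.
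\end{itemize}
These computations are linear programs. If $c=2$ and one player aborts, the other holds him to his minimax value in the remaining ordinary rounds.

A deviator knows his recommendations in advance, and chooses his reports after seeing the whole block. We first show that he nevertheless behaves like a single stage deviation.

\begin{lemma}\label{lem:audit}
Suppose that player $i$ is PPT and that the others follow the plan. Except with negligible probability, for each completed block there is a $d\in\cD_i$ that explains the audit and for which $u_i(\mu,d)$ is within $\eta$ of $i$'s average payoff in the block. If $i$ also follows the plan, then $d$ can be taken to be obedient.
\end{lemma}

\begin{proof}
Fix the block, the list $\mu$, and $i$'s memory at the start of the block so as to maximize the probability of failure. The block can be simulated from $(\key_i,a(1),\dots,a(N))$, and the conclusion can be checked by a linear program. By (S2), we may therefore assume that the recommendations are the $\tilde a(t)$.

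In a given round, let $x$, $b$, and $s_i$ be $i$'s recommendation, action, and signal, and let $o=(a_{-i},s_{-i})$ be the part that he does not see. Let
\[
\psi(s_i,o\mid x,b)=\mu(a_{-i}\mid x)\,Q(s_i,s_{-i}\mid b,a_{-i}),
\]
and use $\psi$ also for its marginals and conditionals. The other players' actions in a block do not depend on their signals. So we can generate the block by drawing each $s_i$ from $\psi(\cdot\mid x,b)$ during play, and drawing the $o$'s independently from $\psi(\cdot\mid x,b,s_i)$ only after $i$ has made his reports $s_i'$.

Let $p$ denote empirical frequencies over all $N$ rounds, and $\hat p$ those over the $N'$ audited rounds. Write $\simeq$ for equality up to $O(\eta^3)$. Since $N\eta^6\ge N'\eta^6=\kappa$, the following hold for all arguments, except with negligible probability:
\begin{enumerate}
\item[(i)] $p(x)\simeq\mu(x)$, by (S1) and Hoeffding's inequality;
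\item[(ii)] $p(x,b,s_i)\simeq p(x,b)\psi(s_i\mid x,b)$, and $i$'s average payoff is $\simeq\sum_{x,b}p(x,b)\E_\mu[u_i(b,a_{-i})\mid x]$, by Azuma's inequality;
\item[(iii)] $\hat p(x,b,s_i)\simeq p(x,b,s_i)$, by Hoeffding's inequality for the choice of the audited rounds;
\item[(iv)] $\hat p(x,b,s_i,s_i',o)\simeq\hat p(x,b,s_i,s_i')\psi(o\mid x,b,s_i)$, by Hoeffding's inequality for the $o$'s.
\end{enumerate}
Define $d$ by $\alpha(b\mid x)=p(b\mid x)$ and $\rho(s_i'\mid x,b,s_i)=\hat p(s_i'\mid x,b,s_i)$, taking it to be obedient where these are undefined. Applying (iv), (iii), (ii), and (i) in turn gives
\[
\hat p(x,b,s_i,s_i',o)\simeq\mu(x,a_{-i})\,\alpha(b\mid x)\,\rho(s_i'\mid x,b,s_i)\,Q(s_i,s_{-i}\mid b,a_{-i}).
\]
Summing over $b$ and $s_i$ gives $\varphi(a,s)\simeq\mu(a)Q^d(s\mid a)$, so $d$ explains the audit for large $\kappa$. By (i) and (ii), $i$'s average payoff is $\simeq u_i(\mu,d)$. If $i$ follows the plan, this $d$ is obedient.
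\end{proof}

\begin{lemma}\label{lem:stable}
The plan is $O(\kappa^{-1/2})$-stable at $r$.
\end{lemma}

\begin{proof}
Assume that the conclusion of Lemma~\ref{lem:audit} holds. If no one deviates, phase 1 never ends, and the average payoffs are $r+O(\eta)$.

Now suppose that player $j$ deviates. Since $\mu(a)\ge\eta$ for all $a$, any two deviations $d,d'$ that explain the same audit satisfy $\|Q^d-Q^{d'}\|_\infty\le2\eta$. Hoffman's theorem \cite{Hof52} says that a point that violates a fixed feasible system of linear constraints by at most $\zeta$ is within $O(\zeta)$ of a solution. We apply it in each phase.

Consider a block of phase 1 whose audit is explained by obedience. The deviation $d$ given by Lemma~\ref{lem:audit} has $\|Q^d-Q\|_\infty\le2\eta$, so it is within $O(\eta)$ of an undetectable one. By (C1), $j$'s average payoff in the block is at most $r_j+O(\eta)$.

In phase 2, player $j$ always has an explaining deviation, so he is never removed from $J$. Consider a maximal run of blocks in which $J$ does not change. In each of them, $j$'s average payoff is at most $\theta_j+\eta$. The deviations that attain the values $\theta_i$, for $i\in J$, all explain the same audit, so together they are within $O(\eta)$ of $\cD_J$. By (C2) and the minimax theorem, the mediator's choice of $\nu$ satisfies $\sum_i\lambda_iu_i(\nu,d_i)\le\sum_i\lambda_ir_i$ for every tuple in $\cD_J$. Thus the increment $x=(\theta_i-\hat r_i)_{i\in J}$ satisfies $\langle\lambda,x\rangle\le O(\eta)$. Since $\|y^+\|_1\le c\kappa$, we get
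\[
\|(y+x)^+\|_2^2\le\|y^++x\|_2^2=\|y^+\|_2^2+2\|y^+\|_1\langle\lambda,x\rangle+\|x\|_2^2\le\|y^+\|_2^2+O(1).
\]
So $y_j\le O(\sqrt\kappa)$ throughout. Summed over the run, $j$'s block averages therefore exceed $r_j$ by a total of $O(\sqrt\kappa)$.

There are at most $c$ such runs. There are at most $c+1$ blocks in which the phase changes, $J$ shrinks, or an abort occurs, and each adds at most $1$ to the total excess. After an abort, $j$'s expected payoff is at most $\mm_j$ per round. We have $\mm_j\le r_j$ by (C2), applied to $J=\{j\}$ and the deviation that always plays a maximin strategy. Dividing the total excess by the number $\kappa$ of blocks completes the proof.
\end{proof}

We are now ready for the folk theorem.

\begin{theorem}\label{thm:folk}
Assume LWE. For every connected game with signals $G$, the set of computational equilibrium payoffs is exactly $\cC(G)$. Moreover, there is a $\beta>0$ such that every $r\in\cC(G)$ is attained, to within $O(\delta^\beta)$, by a perfect computational $O(\delta^\beta)$-NE.
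\end{theorem}

\begin{proof}
Let $r\in\cC(G)$. In each block, the mediator runs $\Setup$ once, evaluates $\Act$ at $N'$ rounds, and solves a few linear programs. So there is a polynomial $T(\kappa)$ that bounds the number of rounds needed to replace it, for all $N\le2^\kappa$. Take $N=N'T$. The epoch length $L=\kappa N+T$ is then at most $\kappa^e$ for some constant $e$ and all large $\kappa$. Take $\kappa=\lfloor k^{1/(e+1)}\rfloor$, so that $L\delta\le1/\kappa$. Lemmas~\ref{lem:stable} and~\ref{lem:compile} give the required equilibrium, with $\beta=1/(2e+2)$.

Conversely, let $\vec M^k$ be a computational $\eps$-NE with $\eps(k)\to0$ whose payoffs converge to $r$. Given $d\in\cD_i$, player $i$ can deviate by running $M_i^k$, replacing each action that it outputs according to $\alpha$, and feeding it a signal drawn according to $\rho$. This deviation is PPT once the probabilities are rounded to $k$ bits, which changes the payoffs by $o(1)$.

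Call the profile output by the original machines the \emph{intended} profile. Given an intended profile $a$, the signals fed to the machines have distribution $Q^d(\cdot\mid a)$. So the distribution of the sequence of intended profiles depends on $i$ and $d$ only through $Q^d$. Let $\nu_k[Q^d]\in\Delta(A)$ be its discounted average. Player $i$'s payoff from the deviation is $u_i(\nu_k[Q^d],d)$, so
\begin{equation}\label{eq:conv}
u_i(\nu_k[Q^d],d)\le r_i+o(1).
\end{equation}
Let $\nu^*$ be a limit point of $\nu_k[Q]$. Then $u(\nu^*)=r$, and (\ref{eq:conv}) for undetectable $d$ gives (C1). If $(d_i)_{i\in J}\in\cD_J$, then $\nu_k[Q^{d_i}]$ is the same distribution $\nu_k$ for all $i\in J$. Hence
\[
\min_a\sum_{i\in J}\lambda_iu_i(a,d_i)\le\sum_{i\in J}\lambda_iu_i(\nu_k,d_i)\le\sum_{i\in J}\lambda_ir_i+o(1),
\]
which gives (C2).
\end{proof}

For two players, the theorem also lets us find the best equilibrium payoff.

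\begin{cor}
Assume LWE. In a two-player game in which each player can influence the other's signal, $r$ is a computational equilibrium payoff if and only if it satisfies (C1) and $r_i\ge\mm_i$ for both players. Any linear function can be maximized over these payoffs in polynomial time.
\end{cor}

\begin{proof}
We have seen that (C2) implies $r_i\ge\mm_i$. Conversely, let $\nu$ be the product of the two minimax punishments. Under $\nu$, a player's recommendation is independent of his opponent's action, so $u_i(\nu,d)\le\mm_i$ for all $i$ and all $d\in\cD_i$. Thus $r_i\ge\mm_i$ implies (C2).

The maximum of $u_i(\nu^*,d)$ over undetectable $d$ is the value of a linear program whose objective is linear in $\nu^*$ and whose constraints do not involve $\nu^*$. By duality, (C1) is equivalent to polynomially many linear constraints on $r$, $\nu^*$, and the dual variables.
\end{proof}

For the game $\Gamma^\leftrightarrow$, this set contains every correlated equilibrium payoff of $\Gamma$. By Proposition~\ref{prop:hard}(b), the highest total payoff that unrestricted players can sustain in the same game is that of the best NE of $\Gamma$, which can be smaller and is NP-hard to compute \cite{CS08}.

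\end{document}
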